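# A 2-complex that embeds topologically, but not piecewise linearly, in ℝ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a finite 2-dimensional simplicial complex that embeds topologically in $\mathbb R^4$ but has no piecewise linear embedding in $\mathbb R^4$. It follows that, for $d\ge 4$, topological and piecewise linear embeddability of $k$-complexes in $\mathbb R^d$ are equivalent exactly when $k\le d-3$. The obstruction is built from the Upsilon invariants of the cone singularities of a hypothetical embedding.

## 1. Introduction

If a finite $k$-complex embeds topologically in $\mathbb R^d$, must it embed piecewise linearly (PL)? Here PL means linear on some subdivision.

The answer is yes when $d-k\ge3$, by Bryant [Br]. It is also yes when $(k,d)=(2,3)$, by work of Bing and Papakyriakopoulos. It can be no in codimension one: the Poincaré homology sphere embeds topologically in $\mathbb R^4$ by Freedman's theorem, but not PL by Rokhlin's. See Matoušek–Tancer–Wagner [MTW] for a discussion of the problem and an example with $(k,d)=(4,5)$. The basic remaining case has been that of 2-complexes in $\mathbb R^4$.

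The positive answers are proved by approximating a given embedding. The best previous results in the case $(2,4)$ show that approximation and smoothing can fail.

* Hayden and Piccirillo [HP], following Matsumoto and Levine–Lidman [LL], found locally flat closed surfaces in 4-manifolds that cannot be approximated by PL embeddings.
* Kim and Powell [KP], answering a question of Winter, found topological slice discs for smoothly slice knots that cannot be approximated by smooth slice discs, even after an isotopy.
* Conway and Galvin [CG] found locally flat nonorientable surfaces in $S^4$ that are not isotopic to smooth ones.

Each of these results concerns a particular embedding of a surface, and every surface has other embeddings that are PL. We rule out all PL embeddings of one complex.

**Theorem A.** *There is a finite 2-dimensional simplicial complex $K$ that embeds topologically in $\mathbb R^4$ and has no PL embedding in $S^4$, and hence none in $\mathbb R^4$. Moreover, $K$ is a subpolyhedron of a PL manifold homeomorphic to $\mathbb R^4$, so the topological embedding is locally tame.*

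The PL embeddings excluded here are arbitrary. In particular, they need not be locally flat. Taking cones settles the question in all higher dimensions.

**Corollary B.** *Let $d\ge4$ and $k\le d$. Topological and PL embeddability in $\mathbb R^d$ are equivalent for finite $k$-complexes if and only if $k\le d-3$.*

The construction uses Quinn's smoothing theorem, so it gives no bound on the size of $K$.

**Outline.** Smooth slicing obstructions do not apply directly, for two reasons. An abstract complex does not remember a knot type, and every knot bounds a PL disc, namely its cone. We therefore study the cone points themselves.

For a PL surface $F\subset S^4$, let $s_t(F)$ be the sum of the invariants $\Upsilon(t)$ of its singularities. If a complex contains enough surfaces related by cutting and pasting, then these sums satisfy linear relations in every PL embedding (§4). Together with a parity constraint for projective planes (§3), the relations force the values of $s_1$ on two particular discs to differ by at least $8$.

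The two discs are attached along a one-sided curve to closed surfaces. A cabling inequality bounds the same difference in terms of the genera of those surfaces (§5). In an exotic $\mathbb R^4$ the genera can be made so small that the bound is $13/2$ (§6).

Summing the singularities of a surface goes back to Fox and Milnor [FM]. Heegaard Floer obstructions that allow for cone points appear, for example, in [LL].

## 2. Conventions and quoted results

Everything is PL unless called topological, and all 4-manifolds are oriented. A *surface* in a 4-manifold is a compact subpolyhedron that is a 2-manifold. It need not be connected, orientable or locally flat.

At an interior point $x$ of a surface $F$, the link of $x$ is a knot $k(F,x)$ in the oriented boundary of a small ball. This knot is trivial except at finitely many *singular points*. We use the standard equivalence between smooth and locally flat PL surfaces in 4-manifolds, and standard facts about regular neighbourhoods [RS].

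For a closed surface $F$, let $e(F)$ be the normal Euler number of the locally flat surface obtained by replacing the cone at each singular point by a pushed-in Seifert surface. This does not depend on the choices. It vanishes if $F$ is orientable and the ambient manifold has $H_2=0$. In $S^4$, Whitney's congruence [Ma] gives
$$e(F)\equiv 2\chi(F)\pmod 4, \tag{2.1}$$
since the replacements change $\chi$ by an even number. For a surface in $B^4$ bounded by a knot, $e$ is measured relative to the Seifert framing.

Write $U$ for the unknot and $k_{p,q}$ for the $(p,q)$-cable of $k$. We use the following theorems.

**(Q1)** (Ozsváth–Stipsicz–Szabó [OSS1].) There are real-valued knot invariants $\Upsilon_k(t)$ that are independent of string orientation, additive under connected sum, and change sign under mirroring. For $0\le t\le1$ they satisfy $|\Upsilon_k(t)|\le t\,g_4(k)$, where $g_4$ is the smooth slice genus. Also $\Upsilon_k(1)\in\mathbb Z$.

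**(Q2)** (Ozsváth–Stipsicz–Szabó [OSS2, Theorem 1.1 and the proof of Theorem 1.2].) If $k$ bounds a smooth connected surface $F\subset B^4$, possibly nonorientable, then
$$|\Upsilon_k(1)-e(F)/4|\le b_1(F;\mathbb Z/2)/2 .$$

**(Q3)** (Chen [Ch].) For coprime $p,q$ with $p>0$, and for $0\le t\le 2/p$,
$$\Upsilon_k(pt)-\tfrac{(p-1)(q+1)t}{2}\le\Upsilon_{k_{p,q}}(t)\le\Upsilon_k(pt)-\tfrac{(p-1)(q-1)t}{2}.$$
We need only the case $\Upsilon_k(1)-\frac12\le \Upsilon_{k_{2,1}}(\frac12)\le\Upsilon_k(1)$.

**(Q4)** (Feller–Miller–Pinzón-Caicedo [FMP].) If $k$ has Seifert genus $g$, then $k_{2,1}$ bounds a topologically locally flat, connected, orientable surface in $B^4$ of genus at most $g$.

**(Q5)** (Freedman–Quinn [FQ, §§9.3 and 8.2].) A proper, topologically locally flat surface in a 4-manifold has a normal bundle extending a given one on the boundary. Every connected noncompact topological 4-manifold, possibly with boundary, is smoothable.

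## 3. Counting singularities

For a surface $F\subset S^4$ and $0\le t\le1$, put
$$s_t(F)=\sum_{x\in\operatorname{int}F}\Upsilon_{k(F,x)}(t).$$
If $F$ is closed, put $u(F)=s_1(F)+e(F)/4$.

**Lemma 3.1.** *Let $F\subset S^4$ be a closed connected surface.*

*(a) If $F$ is orientable of genus $g$, then $|s_t(F)|\le tg$ and $u(F)=s_1(F)$.*

*(b) If $F$ is a projective plane, then $u(F)=\pm\frac12$.*

*Proof.* Choose an arc in $F$ through all singular points. Its regular neighbourhood is a 4-ball meeting $F$ in a disc. The boundary $k$ of this disc is a connected sum of the knots $k(F,x)$, so $\Upsilon_k(t)=s_t(F)$.

The rest of $F$ is a locally flat surface in the complementary ball. It is bounded by the mirror of $k$ and has Euler number $e(F)$. Thus (Q1) gives (a).

In case (b), (Q2) gives $|u(F)|\le\frac12$. On the other hand, $s_1(F)$ is an integer, and $e(F)\equiv2\pmod 4$ by (2.1). Hence $u(F)\in\frac12+\mathbb Z$. ∎

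## 4. Cutting and pasting

Let $R$ be a PL 4-manifold homeomorphic to $\mathbb R^4$. Define an abelian group $\mathcal A(R)$ with one generator $[F]$ for each closed surface $F\subset R$. The generators are actual subsets, not isotopy classes. There are two kinds of relations.

* **Spheres.** $[F]=0$ if $F$ is a disjoint union of 2-spheres, possibly empty.
* **Exchange.** Let $X,X',Y,Y'\subset R$ be surfaces with the same boundary $\gamma$, possibly empty. Suppose that $X$ and $X'$ coincide near $\gamma$, that $Y$ and $Y'$ coincide near $\gamma$, and that each of $X,X'$ meets each of $Y,Y'$ exactly in $\gamma$. Then
$$[X\cup Y]+[X'\cup Y']=[X\cup Y']+[X'\cup Y].$$

In an exchange, $X$ may intersect $X'$ arbitrarily, and $Y$ may intersect $Y'$. Taking $\gamma=X'=Y'=\varnothing$ shows that $[\,\cdot\,]$ is additive under disjoint union.

**Lemma 4.1.** *Suppose we are given finitely many identities $\sum_j n_j[F_j]=0$ in $\mathcal A(R)$, and a compact 2-dimensional polyhedron $Z\subset R$. Then there is a compact 2-dimensional polyhedron $K\subset R$, containing $Z$ and all the $F_j$, with the following property. For every PL embedding $f\colon K\to S^4$ and each of the given identities,*
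$$\sum_j n_j\,s_t(f(F_j))=0\quad(0\le t\le 1),\qquad \sum_j n_j\,u(f(F_j))=0 .$$

*Proof.* Each identity is an integer combination of finitely many defining relations. Let $K$ be the union of $Z$, the $F_j$, and all surfaces occurring in these relations. This is a finite union of compact subpolyhedra, hence a compact subpolyhedron. It remains to check that $s_t\circ f$ and $e\circ f$ respect each relation used.

Both vanish on unions of spheres, by Lemma 3.1(a) and orientability.

Since $f$ is an embedding, it carries an exchange configuration to an exchange configuration in $S^4$. At each point, the germs of surfaces occurring on the two sides of the relation are the same, counted with multiplicity. So $s_t$ respects the relation.

For $e$, note that the four closed surfaces coincide near $\gamma$. Move $\gamma$ slightly within this common part so that it avoids the singular points, and fix a normal framing along it. The Euler number of each closed surface is then the sum of the relative Euler numbers of its two halves. So $e$ respects the relation too. ∎

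Fix a locally flat projective plane $\mathbb P\subset R$ with $e(\mathbb P)=2$.

**Proposition 4.2.** *If $F\subset R$ is a closed locally flat surface with $e(F)=2m$, then $[F]=m[\mathbb P]$. In particular, $[F]=0$ if $F$ is locally flat and orientable.*

*Proof.* **Step 1: surgery preserves the class.** Let $F'$ be obtained from a closed surface $F$ by surgery along a 3-dimensional 1-handle or 2-handle $h$. Suppose that some 3-manifold $W^+\subset R$ contains in its interior both $h$ and a neighbourhood of $F\cap h$ in $F$. We show that $[F]=[F']$.

Let $\beta$ be a small derived neighbourhood of $h$ in $W^+$. It is a 3-ball. Put $X=F\cap\beta$ and $X'=F'\cap\beta$. One of these is a pair of discs and the other is an annulus. Their common boundary $\gamma$ is a pair of circles in $\partial\beta$, which bounds a pair of disjoint discs $\delta\subset\partial\beta$.

Let $Y$ be the closure of $F\setminus\beta$. Choose an outer collar $\partial\beta\times[0,1]\subset W^+$ meeting $Y$ in $\gamma\times[0,1]$, and put
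$$Y'=\gamma\times[0,1]\ \cup\ \delta\times\{1\}.$$
Both $X\cup Y'$ and $X'\cup Y'$ are unions of spheres. The exchange relation therefore gives $[F]=[F']$.

**Step 2: a connected locally flat $F$ with $e(F)=0$ bounds a 3-manifold.** This is the usual Seifert hypersurface construction (cf. [GL]), which we check in $R$.

Let $\nu$ be a normal disc bundle of $F$ and let $E=R\setminus\operatorname{int}\nu$. Let $w\in H^1(E;\mathbb Z/2)$ be the mod 2 linking number with $F$. Since $e(F)=0$, the circle bundle $\partial\nu\to F$ has a section $\sigma$. The class dual to $\sigma(F)$ agrees with $w$ on a fibre. So on $\partial\nu$ their difference is pulled back from $H^1(F;\mathbb Z/2)$.

We may alter $\sigma$ by any element of the twisted cohomology group $H^1(F;\mathbb Z^{w_1})\cong H_1(F;\mathbb Z)$. This group surjects onto $H_1(F;\mathbb Z/2)\cong H^1(F;\mathbb Z/2)$. Hence we can arrange that $\sigma(F)$ is dual to $w|_{\partial\nu}$.

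The class $w$ vanishes outside a large topological ball in $R$. So it is represented by a map $E\to\mathbb{RP}^N$ that is transverse to $\mathbb{RP}^{N-1}$, for which the preimage of $\mathbb{RP}^{N-1}$ is compact with boundary $\sigma(F)$. Adding the radial collar from $\sigma(F)$ to $F$ gives a compact 3-manifold $W\subset R$ with $\partial W=F$. Prolonging this collar slightly through $F$ gives a 3-manifold $W^+$ containing $W$ in its interior.

**Step 3: a locally flat $F$ with $e(F)=0$ has $[F]=0$.** Near an arc joining two components, $F$ looks like two parallel planes in a hyperplane of $\mathbb R^4$. By Step 1 we may tube the components together without changing $[F]$. This also preserves $e(F)$, so we may assume that $F$ is connected.

Take $W$ from Step 2 and build it from the empty set, one handle at a time. A 0-handle or 3-handle adds or removes a sphere in the boundary. A 1-handle or 2-handle changes the boundary as in Step 1. Hence $[F]=[\partial W]=0$.

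**Step 4: the general case.** Every ball in $R$ contains locally flat projective planes with Euler numbers $2$ and $-2$. If $\mathbb P'$ is one of them, choose a small one $\mathbb P''$ with the opposite Euler number, disjoint from $\mathbb P'$. Step 3 gives $[\mathbb P']=-[\mathbb P'']$. The same $\mathbb P''$ can be used for any two planes with equal Euler number, so $[\mathbb P']=\frac12e(\mathbb P')[\mathbb P]$.

Now add to $F$ a collection of $|m|$ disjoint small projective planes, with total Euler number $-2m$, and apply Step 3. ∎

## 5. Discs attached along a one-sided curve

**Lemma 5.1.** *Let $P$ be a knot in a solid torus with a chosen longitude. Suppose that $P$ meets some meridian disc transversely in exactly two points, of the same sign. Then for every knot $k$, the satellite $P(k)$ satisfies*
$$-\tfrac32\ \le\ \Upsilon_{P(k)}(\tfrac12)-\Upsilon_{P(U)}(\tfrac12)-\Upsilon_k(1)\ \le\ 1 .$$

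*Proof.* The knot $P(k)$ is the closure of a product of two tangles, each with two strands running in the same direction. The first is $P$ cut along the meridian disc, and its closure is $P(U)$. The second is the zero-framed 2-parallel of a knotted arc of type $k$, and its closure is the link $k_{2,0}$.

Two oriented band moves turn the closure of the product into the split union of the two closures. A third turns $k_{2,0}$ into $k_{2,1}$, and a fourth forms the connected sum. So there is a genus two cobordism from $P(k)$ to $P(U)\,\#\,k_{2,1}$. By (Q1),
$$|\Upsilon_{P(k)}(\tfrac12)-\Upsilon_{P(U)}(\tfrac12)-\Upsilon_{k_{2,1}}(\tfrac12)|\le1 .$$
Now apply (Q3). ∎

**Proposition 5.2.** *Let $C\subset S^4$ be a circle. For $i=0,1$, let $D_i\subset S^4$ be a disc and let $N_i\subset S^4$ be a closed connected surface. Assume that:*

1. *$D_i\cap N_i=\partial D_i=C$;*
2. *$C$ is one-sided in $N_i$, and $N_i\setminus C$ is orientable of genus $g_i$;*
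3. *$D_0$ and $D_1$ coincide near $C$, as do $N_0$ and $N_1$;*
4. *there is an orientable surface $\Gamma\subset S^4$ with $\partial \Gamma=C=\Gamma\cap D_i$ for $i=0,1$.*

*Then*
$$\bigl|\,s_1(D_1)-s_1(D_0)+s_{1/2}(N_1)-s_{1/2}(N_0)\,\bigr|\ \le\ \frac{g_0+g_1+5}{2}.$$

No local flatness is assumed, even along $C$. The surface $\Gamma$ may meet the $N_i$.

*Proof.* Triangulate $S^4$ so that all these sets are subcomplexes. Take the triangulation so fine that $D_0,D_1$ have the same simplices meeting $C$, and likewise $N_0,N_1$. Let $\nu$ and $B_i$ be the second derived neighbourhoods of $C$ and $D_i$. Then $\nu\cong S^1\times B^3$, and $B_i\supset\nu$ is a 4-ball. The curves
$$a=D_i\cap\partial\nu,\qquad b=N_i\cap\partial\nu$$
do not depend on $i$. The curve $b$ bounds the Möbius band $N_i\cap\nu=N_i\cap B_i$.

Let $\Theta_i$ be the closure of $B_i\setminus\nu$. It is a regular neighbourhood, in the exterior of $\nu$, of the disc $D_i'=D_i\setminus\operatorname{int}\nu$. It is disjoint from $N_i\cup\Gamma$. It meets $\partial\nu$ in a solid torus neighbourhood $\tau$ of $a$, which does not depend on $i$. Put
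$$V=\overline{\partial\nu\setminus\tau},\qquad E_i=\overline{\partial\Theta_i\setminus\tau}.$$
Then $\partial B_i=V\cup E_i$ and $b\subset V$. We identify the knot $b\subset\partial B_i$ as a satellite.

**The pattern.** A transverse 3-ball of $\nu$ at the midpoint of an edge of $C$ has as its boundary a sphere $\{pt\}\times S^2\subset\partial\nu$. This sphere meets $a$ once, and meets $b$ twice with the same sign.

By the light bulb trick, $a$ is isotopic to $S^1\times\{pt\}$. So $V$ is a solid torus, and the sphere cuts out a meridian disc of $V$. The boundary of this disc is a meridian of $a$. Thus $P=(V,b)$, with any longitude, satisfies the hypothesis of Lemma 5.1.

**The companion.** The knot $a\subset\partial\Theta_i\cong S^3$ is a connected sum $k_i$ of the singularity knots of $D_i$. To see this, engulf the singular points in a ball around an arc, as in Lemma 3.1. The rest of $D_i'$ is a locally flat annulus with a product neighbourhood. In particular,
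$$\Upsilon_{k_i}(1)=s_1(D_i).$$
The manifold $E_i$ is the exterior of $k_i$, and its meridian is glued to the meridian of $V$. Hence $V\subset\partial B_i$ is a tubular neighbourhood of a knot of type $k_i$.

**The longitude.** Let $\lambda_i\subset\partial V$ be the Seifert longitude of $E_i$. We claim that $\lambda_0=\pm\lambda_1$ in $H_1(\partial V)$.

Orient the closed surfaces $D_i\cup\Gamma$ so that they agree on $\Gamma$. Their difference is a 2-cycle supported in $D_0'\cup D_1'$. It misses $\Gamma$, so it has linking number zero with $C$. Every curve in $\partial V$ is homologous in $\nu\setminus a$ to a multiple of $C$, and $\nu\setminus a$ also misses this cycle. Therefore the two homomorphisms
$$\operatorname{lk}(\,\cdot\,,D_i\cup\Gamma)\colon H_1(\partial V)\to\mathbb Z\qquad(i=0,1)$$
are equal.

They take the value $\pm1$ on the meridian of $a$. The $i$-th one vanishes on $\lambda_i$, because $\lambda_i$ bounds in $E_i$ and $E_i$ misses $D_i\cup\Gamma$. So $\lambda_0$ and $\lambda_1$ generate the same kernel, which proves the claim.

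**The estimate.** We have shown that $b\subset\partial B_i$ is $P(k_i)$, with the same pattern and longitude for both values of $i$. Cap off $N_i\setminus\operatorname{int}B_i$ with the cone on $b$ in $B_i$. The result is a closed orientable surface of genus $g_i$.

Let $\kappa$ be the contribution to $s_{1/2}(N_i)$ from points of $C$. By (3), it does not depend on $i$. Lemma 3.1(a) gives
$$\bigl|\Upsilon_{P(k_i)}(\tfrac12)+s_{1/2}(N_i)-\kappa\bigr|\le g_i/2\qquad(i=0,1).$$
Lemma 5.1 gives
$$\bigl|\Upsilon_{P(k_1)}(\tfrac12)-\Upsilon_{P(k_0)}(\tfrac12)-\bigl(s_1(D_1)-s_1(D_0)\bigr)\bigr|\le\tfrac52 .$$
These three inequalities imply the proposition. ∎

## 6. A configuration in an exotic ℝ⁴

Let $J=T_{2,17}\subset S^3$. It bounds a Seifert surface $G$ of genus $8$. It also bounds the standard Möbius band $M$ with $17$ half twists, which induces the framing $34$ on $J$.

Let $H$ be a regular neighbourhood of $G$ in $S^3$. Let $\mu\subset\operatorname{int}H$ be a thin Möbius band with core $J$ and boundary $L=J_{2,1}$. Let $G'\subset\operatorname{int}H$ be a Seifert surface for $L$, formed from two parallel copies of $G$ and a half-twisted band.

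The next lemma is the standard construction of an exotic $\mathbb R^4$ from a topological slice surface (cf. [GS, §9.4]).

**Lemma 6.1.** *There is a PL manifold*
$$R=B\ \cup\ S^3\times[-2,2]\ \cup\ R_+$$
*homeomorphic to $\mathbb R^4$, where $B$ is a 4-ball with boundary $S^3\times\{-2\}$ and $\partial R_+=S^3\times\{2\}$, such that $L\times\{2\}$ bounds a proper, locally flat, connected, orientable PL surface $\Sigma_1\subset R_+$ of genus at most $8$.*

*Proof.* View $B\cup S^3\times[-2,2]$ as a standard ball in $S^4$. By (Q4), $L\times\{2\}$ bounds a topologically locally flat surface $\Sigma_1$ of genus at most $8$ in the complementary ball. By (Q5), it has a normal bundle $\Sigma_1\times D^2$, which we may take to be standard over the boundary. The union of the first ball with $\Sigma_1\times D^2$ therefore has a PL structure in which $\Sigma_1$ is PL and locally flat.

The closure of the complement of this union is a connected topological 4-manifold. Delete an interior point and smooth the result using (Q5). The two pieces are glued by a homeomorphism of closed 3-manifolds. By Moise's theorem this is isotopic to a PL homeomorphism. Gluing by the latter gives a PL manifold $R$ homeomorphic to $S^4$ minus a point. ∎

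Fix this $R$, and put $\Omega=H\times[-2,2]$.

**Lemma 6.2.** *There are an orientation-preserving embedding $j\colon H\to S^3$ and a PL homeomorphism $\Phi$ of $R$ such that $j(J)$ and $j(L)$ are unknots and $\Phi(x,s)=(j(x),s)$ for all $(x,s)\in\Omega$.*

*Proof.* We use Kauffman's band passes [Ka]. The determinant of $J$ is $17\equiv1\pmod 8$, so its Arf invariant vanishes. Hence $G$ can be presented as a disc with bands attached in the standard symplectic pattern, with the Seifert form even on the core of every band.

Passing bands through one another, and through themselves, unknots and unlinks the bands. It also removes full twists in pairs. So band passes and isotopies convert $G$ into the standard genus $8$ Seifert surface of the unknot.

Perform these moves on the thickened bands, which are the 1-handles of $H$. This gives an embedding $j$ with $j(J)$ unknotted. The Seifert framing of $J$ is determined by $G$, so $j$ preserves it. Hence $j(L)$ is the $(2,1)$-cable of the unknot, which is an unknot.

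It remains to realize each move, crossed with $[-2,2]$, by a homeomorphism of $R$. Extend $S^3\times[-2,2]$ to an open subset $S^3\times\mathbb R\subset R$. Choose a PL function $\rho\colon\mathbb R\to[0,1]$ equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. An ambient isotopy $g_r$ of $S^3$ is realized by
$$\hat g(x,s)=(g_{\rho(s)}(x),s).$$

A band pass involves two disjoint handle segments $\beta,\beta'$ in a ball that meets the handlebody in nothing else. It moves $\beta$ by an isotopy $g_r$ supported in this ball, while leaving $\beta'$ in place. Choose a PL function $\varphi$ on $S^3$ equal to $10$ on $\beta'$ and to $0$ on $\beta\cup g_1(\beta)$. Put $T(x,s)=(x,s+\varphi(x))$. Then $T^{-1}\hat gT$ realizes the band pass.

All these homeomorphisms have compact support in $S^3\times\mathbb R$, so they extend to $R$. ∎

Let $\Delta_1\subset B$ be the cone on $J\times\{-2\}$. The unknots $j(J)\times\{-2\}$ and $j(L)\times\{2\}$ bound proper locally flat discs in $B$ and $R_+$ respectively. Let $\Delta_0$ and $\Sigma_0$ be the images of these discs under $\Phi^{-1}$. Then, for $i=0,1$,
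$$\Delta_i\cap\Omega=\partial\Delta_i=J\times\{-2\},\qquad \Sigma_i\cap\Omega=\partial\Sigma_i=L\times\{2\},\qquad \Delta_i\cap\Sigma_i=\varnothing .$$

Put $C=J\times\{0\}$ and $\Gamma=G\times\{0\}$, and define
$$
\begin{aligned}
D_i&=\Delta_i\ \cup\ J\times[-2,0],\\
N_i&=\mu\times\{0\}\ \cup\ L\times[0,2]\ \cup\ \Sigma_i .
\end{aligned}
$$
These subsets of $R$ satisfy conditions (1)–(4) of Proposition 5.2, with $g_0=0$ and $g_1\le8$.

We also need the closed surfaces
$$
\begin{aligned}
A_i&=D_i\cup\Gamma,\\
S_i&=G'\times\{0\}\ \cup\ L\times[0,2]\ \cup\ \Sigma_i,\\
Q&=D_1\ \cup\ M\times\{0\}.
\end{aligned}
$$
The $A_i$ and $S_i$ are orientable, and $Q$ is a projective plane.

**Lemma 6.3.** *In $\mathcal A(R)$,*
$$[A_0]=[S_0]=[S_1]=0,\qquad [A_1]=[Q]\pm17\,[\mathbb P].$$

*Proof.* The surfaces $A_0,S_0,S_1$ are locally flat and orientable, so their classes vanish by Proposition 4.2.

For the last identity, use the exchange along $\gamma=J\times\{-1\}$ with
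$$
\begin{aligned}
X&=\Delta_1\cup J\times[-2,-1], & Y&=J\times[-1,0]\cup G\times\{0\},\\
X'&=G\times\{-2\}\cup J\times[-2,-1], & Y'&=J\times[-1,0]\cup M\times\{0\}.
\end{aligned}
$$
It gives
$$[A_1]+[X'\cup Y']=[Q]+[X'\cup Y].$$
The surface $X'\cup Y$ is locally flat and orientable, so its class vanishes. The surface $X'\cup Y'$ is also locally flat. Up to sign, its Euler number is the difference of the framings that $M$ and $G$ induce on $J$ [GL], which is $34$. So its class is $\pm17[\mathbb P]$, by Proposition 4.2. ∎

## 7. Proofs of the main results

*Proof of Theorem A.* Apply Lemma 4.1 to the identities of Lemma 6.3 and to
$$Z=D_0\cup D_1\cup N_0\cup N_1\cup\Gamma .$$
We obtain a compact 2-dimensional polyhedron $K\subset R$, which we triangulate as a finite complex. Since $R$ is homeomorphic to $\mathbb R^4$, the complex $K$ embeds topologically in $\mathbb R^4$.

Suppose that $f\colon K\to S^4$ is a PL embedding. For $F\subset K$, write $F^*=f(F)$.

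The surfaces $A_i^*$ are orientable, so $s_1(A_i^*)=u(A_i^*)$. By the choice of $K$,
$$s_1(A_0^*)=0,\qquad s_1(A_1^*)=u(Q^*)\pm17\,u(\mathbb P^*).$$
Lemma 3.1(b) gives $|u(Q^*)|=|u(\mathbb P^*)|=\frac12$. Hence $|s_1(A_1^*)|\ge8$. The surfaces $A_0^*$ and $A_1^*$ coincide near $\Gamma^*$, so singular points on $\Gamma^*$ contribute equally to both. Therefore
$$|s_1(D_1^*)-s_1(D_0^*)|=|s_1(A_1^*)-s_1(A_0^*)|\ge8. \tag{7.1}$$

Next, $N_i$ and $S_i$ have the same germ at every point of $\Sigma_i$. The remaining parts of these surfaces lie in $\operatorname{int}\Omega$, where $N_0$ coincides with $N_1$ and $S_0$ coincides with $S_1$. The embedding $f$ preserves equality of germs. Hence
$$s_{1/2}(N_1^*)-s_{1/2}(N_0^*)=s_{1/2}(S_1^*)-s_{1/2}(S_0^*)=0, \tag{7.2}$$
where the last equality holds by the choice of $K$.

Conditions (1)–(4) of Proposition 5.2 are also preserved by $f$. That proposition, together with (7.1) and (7.2), gives
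$$8\ \le\ \frac{0+8+5}{2}=\frac{13}{2},$$
a contradiction. ∎

*Proof of Corollary B.* For $k\le d-3$, the equivalence is Bryant's theorem [Br].

For the converse, put $K_4=K$ and let $K_{d+1}$ be the cone on $K_d$. Then $\dim K_d=d-2$. A topological embedding $K_d\to S^d$ cones to an embedding $K_{d+1}\to B^{d+1}$. So $K_d$ embeds topologically in $\mathbb R^d$ for every $d\ge4$.

A PL embedding $K_{d+1}\to S^{d+1}$ would induce, on the links of the cone point, a PL embedding $K_d\to S^d$. By induction from Theorem A, no such embedding exists. This settles the case $k=d-2$. For $k=d-1$ or $k=d$, add a disjoint $k$-simplex to $K_d$. ∎
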